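\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\X{\mathcal X}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\SS{\mathcal S}
\def\EE{\mathcal E}
\def\ZZ{\mathcal Z}
\def\ep{\epsilon}
\def\ff{\mathbf f}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Polynomial averages outside a thin set of lengths]{Pointwise convergence of polynomial ergodic averages outside a thin set of lengths and its applications}
\author{Claude}
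\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, the almost everywhere behavior of polynomial multiple ergodic averages is studied for arbitrary systems and any number of functions. It is shown that if $p_1,\dots,p_d$ are pairwise independent integral polynomials, then for almost every $x$ the averages
$$\frac1N\sum_{n=1}^N f_1(T^{p_1(n)}x)\cdots f_d(T^{p_d(n)}x)$$
converge as $N\to\infty$ outside a set of $N$ on which the sum of $1/(N\log N\log\log N)$ is finite. In particular, the doubly logarithmic averages converge almost everywhere.

As applications, it is proved that for non-linear $p$ almost every sequence $(f(T^{p(n)}x))_{n\in\Z}$ has a unique doubly logarithmic Furstenberg system, and a pointwise version of the Frantzikinakis--Host theorem on non-commuting transformations is obtained. Whether the exceptional set of $N$ can be removed is left open.
\end{abstract}

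\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We write $[N]=\{1,\dots,N\}$, and $\E_{a\in A}$ and $\PP_{a\in A}$ refer to the uniform measure on a finite set $A$. A polynomial is \emph{integral} if it maps $\Z$ into $\Z$. Polynomials $p_1,\dots,p_d$ are \emph{pairwise independent} if the polynomials $p_i-p_i(0)$ are non-zero and no two of them are proportional. A \emph{measure-preserving system} (m.p.s.) $(X,\X,\mu,T)$ consists of a Lebesgue probability space and an invertible transformation preserving $\mu$.

\subsection{Polynomial multiple ergodic averages}

For a m.p.s., integral polynomials $p_i$ and $f_i\in L^\infty(\mu)$, consider
\begin{equation}\label{main}
A_N(x)=\frac1N\sum_{n=1}^N f_1(T^{p_1(n)}x)\cdots f_d(T^{p_d(n)}x).
\end{equation}
Host and Kra \cite{HK05b} and Leibman \cite{L05a} proved convergence in $L^2(\mu)$. Convergence almost everywhere is a case of the Furstenberg--Bergelson--Leibman conjecture (see the survey \cite{Mirek}), and it is Conjecture~1 of Huang, Shao and Ye \cite{HSY}.

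For arbitrary systems, Bourgain settled the case $d=1$ \cite{B89} and the case of two linear polynomials \cite{B90}. Krause, Mirek and Tao \cite{KMT} treated the pair $n,p(n)$ with $\deg p\ge2$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated any number of polynomials of distinct degrees, also for commuting transformations. Recent preprints of OpenAI (see \cite{OAI}) cover three linear polynomials, and any number of linear polynomials when $T$ is mixing. For general polynomials the conjecture is known for special systems, such as $K$-systems \cite{DL} and nilsystems \cite{L05b}. None of the theorems for arbitrary systems applies to a family containing several non-linear polynomials of the same degree.

\subsection{Furstenberg systems of polynomial orbits}

Such families are forced on us when we ask for the statistics of one sequence $z_x=(f(T^{p(n)}x))_{n\in\Z}$, because its correlations involve $p(n),p(n+1),\dots,p(n+d-1)$. Frantzikinakis \cite[Problem~1]{F22} asked whether, for $T$ ergodic and $\deg p\ge 2$, almost every $z_x$ has a unique Furstenberg system, equal to the product of an infinite-step pro-nilsystem and a Bernoulli system. Huang, Shao and Ye \cite{HSY} established this structure along a subsequence of lengths chosen in terms of $T$ and $f$. They reduced uniqueness to Conjecture~1. Their pointwise results on non-commuting transformations are conditional on it as well.

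\subsection{Main results}

Call $\mathcal N\subseteq\N$ \emph{thin} if
$$\sum_{N\in\mathcal N,\ N\ge16}\frac1{N\log N\log\log N}<\infty.$$
The sum over all $N\ge16$ diverges. A sequence \emph{converges outside a thin set} if it converges along the complement of some thin set. Our main result is the following.

\begin{itemize}
\item[$\blacklozenge$] For every m.p.s., all pairwise independent integral polynomials $p_1,\dots,p_d$ and all bounded functions, for a.e.\ $x$ the averages \eqref{main} converge outside a thin set to their $L^2$ limit. Consequently
$$\frac1{\log\log N}\sum_{n=2}^N\frac{f_1(T^{p_1(n)}x)\cdots f_d(T^{p_d(n)}x)}{n\log n}$$
converges almost everywhere as $N\to\infty$ through all integers (Theorem~\ref{thmA}).
\end{itemize}

This covers all linearly independent families, all families with a common leading term of degree at least two, and families such as $\{n,n^2,n+n^2\}$. It has two applications.

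\begin{itemize}
\item[$\blacktriangle$] If $T$ is ergodic and $\deg p\ge2$, then for a.e.\ $x$ the empirical measures of $z_x$ converge outside a thin set. Thus the problem of Frantzikinakis has a positive answer for doubly logarithmic Furstenberg systems (Theorem~\ref{thmB}).
\item[$\blacktriangledown$] If $T,S$ are ergodic, $T$ has zero entropy and $\deg p\ge2$, then for a.e.\ $x$ the averages $\frac1N\sum_{n\le N}f(T^nx)g(S^{p(n)}x)$ converge outside a thin set. No commutativity is assumed (Theorem~\ref{thmC}).
\end{itemize}

These results fall short of Conjecture~1 in two ways. We do not remove the thin set, which depends on $x$ and may have positive upper logarithmic density. We also exclude proportional polynomials. On the other hand, the results do not follow from mean convergence. Indicators of independent sets of measure $1/K$, held constant for $2^K\le\log\log N<2^{K+1}$, tend to $0$ in $L^2$, while their doubly logarithmic means diverge almost everywhere.

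\subsection{Ideas of the proof}

The example shows what has to be excluded: each of $J$ lengths could be bad on its own set of measure about $1/J$. We proceed in three steps.

First, at most scales and outside a set of points of density $J^{-2}$, the averages are bounded \emph{pointwise} by Gowers norms on residue classes, with a constant independent of $J$. This is where pairwise independence is used. Second, on each residue class the functions can then be replaced by nilsequences. The averages attached to a set of classes can change only about as many times as the total dimension of these nilsequences. Third, the cube $[d]^L$ has $L/d$ times as many lines with one wildcard as it has points. A random embedding of this cube into the residue classes shows that the times of change cannot depend much on $x$. So $J$ lengths can be replaced by $\log^C J$ lengths chosen by stopping times, and we iterate.

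The main tools are the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, the box norm estimates of Kravitz, Kuca and Leng \cite{KKL}, and quantitative equidistribution on nilmanifolds \cite{GT,TT,Leng}. The energy arguments are of the kind used in arithmetic regularity \cite{GT10}. Lemma~\ref{corr} is a finitary form of the anti-uniformity of correlation sequences in \cite{F15}. The third step was suggested by the Katz--Trevisan bound for locally decodable codes \cite{KT}, and its configuration is the one in the Hales--Jewett theorem.

\subsection{Organization of the paper}

Section~\ref{s2} collects notation and quoted results. Section~\ref{s3} studies pairwise independent joinings of nilmanifolds, and Section~\ref{s4} derives the pointwise bound. Section~\ref{s5} reduces the number of lengths. The convergence theorem is proved in Section~\ref{s6} and applied in Section~\ref{s7}. Section~\ref{s8} lists questions. The appendix explains how two quoted results take the form used here.

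\section{Preliminaries}\label{s2}

\subsection{Thin sets}

\begin{lem}\label{thin}
\begin{enumerate}
\item $a_N\to a$ outside a thin set if and only if $\{N:|a_N-a|>\tau\}$ is thin for all $\tau>0$. For countably many such sequences one thin set suffices.
\item If $(z_n)$ is bounded and $\E_{n\in[N]}z_n\to a$ outside a thin set, then
$$\frac1{\log\log N}\sum_{n=2}^N \frac{z_n}{n\log n}\longrightarrow a.$$
\end{enumerate}
\end{lem}

\begin{proof}
Given countably many thin sets, a union of sufficiently remote tails of them is thin. This gives (1). For (2) put $w(n)=1/(n\log n)$. Partial summation gives
$$\sum_{2\le n\le N}w(n)z_n=\sum_{2\le m<N}m\big(w(m)-w(m+1)\big)\E_{n\in[m]}z_n+O(1),$$
and $m(w(m)-w(m+1))\sim w(m)$. By Kronecker's lemma a thin set contributes $o(\log\log N)$.
\end{proof}

\subsection{Conventions}

Until Section~\ref{s6} we fix $d\ge2$ and pairwise independent $p_1,\dots,p_d\in\Z[n]$ of degree at most $k$ with $p_i(0)=0$. Constants $C,c>0$ depend only on these polynomials and may change from line to line. For $0<\delta\le1/2$, the symbol $M(\delta)$ stands for a quantity $\exp(\log^C(4/\delta))$. Products of such quantities, and $M(1/M(\delta))$, have the same form.

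A function is \emph{$1$-bounded} if it takes values in $[-1,1]$. For $1$-bounded functions $\ff=(f_1,\dots,f_d)$ on $\Z$ put
$$A_N\ff(x)=\E_{n\in[N]}\prod_{i=1}^df_i(x+p_i(n)).$$
For an interval $I\subseteq\Z$ let $I[a,q]=\{y\in I:y\equiv a\bmod q\}$.

\subsection{Gowers norms and nilsequences}

For a progression $P=\{a+qm:m\in[n]\}$ let $\psi'(m)=\psi(a+qm)1_{[n]}(m)$ and
$$\|\psi\|_{U^s(P)}^{2^s}=n^{-s-1}\sum_{m\in\Z,\ h\in\Z^s}\ \prod_{\omega\in\{0,1\}^s}\psi'(m+\omega\cdot h).$$

We follow \cite{GT} for filtered nilmanifolds $G/\Gamma$ (with $G$ connected and simply connected), their metrics, polynomial sequences, and horizontal characters $\chi:G\to\R/\Z$ of size $|\chi|$. \emph{Complexity at most $Q$} means that the Mal'cev basis is $Q$-rational. All filtrations will have degree at most $C$. A \emph{$Q$-function} is a $1$-bounded function on $G/\Gamma$ with Lipschitz constant at most $Q$. We abbreviate $F(g(y)\Gamma)$ to $F(g(y))$. A polynomial sequence extends to real arguments, so a nilsequence given on a progression extends to $\Z$. The sequence $g(x+p_i(n))$ is polynomial in $(x,n)$ for a filtration of $k$ times the degree.

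\begin{thm}[{\cite[Theorem~1.2]{LSS}}]\label{inv}
Let $2\le s\le C$, $|f|\le2$ and $\|f\|_{U^s(P)}\ge\delta$, with $f$ real. Then $\E_{y\in P}f(y)F(g(y))\ge1/M(\delta)$ for some polynomial sequence $g$ and $M(\delta)$-function $F$ on a nilmanifold of degree $s-1$, dimension at most $\log^C(4/\delta)$ and complexity at most $M(\delta)$.
\end{thm}

We use it through the following remark. Let $f,\phi,\psi$ be $1$-bounded with $\E_P(f-\phi)\psi\ge\theta>0$, and let $\phi'$ be $\phi+\theta\psi$ truncated to $[-1,1]$. Then
\begin{equation}\label{energy}
\E_P(f-\phi')^2\le\E_P(f-\phi)^2-\theta^2.
\end{equation}

The next lemma is a consequence of \cite[Theorems~1.1 and~1.6]{KKL}; see the appendix.

\begin{lem}\label{pet}
There is $s_1\ge2$ with the following property. Let an interval $I$ with $|I|\ge N^{k+1}$ be divided into intervals $I'$ of length $H\le N^{1/2}$. For $1$-bounded $\ff$ and every $j$,
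$$\E_{x\in I}|A_N\ff(x)|\le C\big(\E_{I'}\|f_j\|_{U^{s_1}(I')}\big)^c+CH^{-c}.$$
\end{lem}

\subsection{Equidistribution}

Let $B=B^1\times\dots\times B^r$ be a box in $\Z^r$, where $r\le3$. A polynomial sequence $g:\Z^r\to G$ is \emph{$Q$-obstructed on $B$} if some non-trivial horizontal character $\chi$ with $|\chi|\le Q$ satisfies
$$\|\chi(g(m+e_i))-\chi(g(m))\|_{\R/\Z}\le Q/|B^i|\qquad(m\in B,\ 1\le i\le r).$$
It is then $Q$-obstructed on every sub-box. For a dimension bound $D$ put $E=E(D)=\exp((D+2)^C)$ with $C$ large. Taking products of nilmanifolds of total dimension at most $D$, and combining functions on them, replaces a bound $Q\ge2$ by at most $Q^E$.

The following is the theory of Green and Tao \cite{GT}, with the dependence on the dimension from \cite[Appendix~A]{TT} and \cite{Leng}; see the appendix.

\begin{thm}\label{equi}
Let $G/\Gamma$ have dimension at most $D$ and complexity at most $Q\ge2$, and let all sides of $B$ have length at least $Q^{2E}$.
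\begin{enumerate}
\item Suppose that $g$ is not $Q^E$-obstructed on $B$. Then for each $Q$-function $F$, the mean of $F(g(m))$ over any residue class of modulus at most $Q$ in $B$ is within $1/Q$ of $\int F$.
\item Suppose that $g$ is $Q$-obstructed on $B$. Then there are a modulus $q\le Q^E$ and a polynomial sequence $g'$, on a nilmanifold of smaller dimension and complexity at most $Q^E$, with the following property. For each $Q$-function $F$ and each box $B'\subseteq B$ whose sides are shorter by a factor at least $Q^E$, there are $Q^E$-functions $F_a$ with $|F(g(m))-F_{m\bmod q}(g'(m))|\le1/Q$ on $B'$.
\item Let $r=1$ and $q\le Q$. Then $B$ can be partitioned into progressions $P$, each inside one residue class modulo $q$, such that
$$\Big|\E_{n\in P}F(g(n))-\int F\,d\lambda_P\Big|\le1/Q$$
for all $Q$-functions $F$. Here $\lambda_P$ is the invariant probability measure on a compact orbit of a closed connected subgroup $H_P$. If $G/\Gamma$ is a product, and the projection of $g$ to a sub-product is not $Q^E$-obstructed on $B$, then $H_P$ projects onto the group of that sub-product.
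\end{enumerate}
\end{thm}

\begin{lem}[{\cite[Lemma~4.5]{GT}}]\label{rec}
Let $P$ be a real polynomial of degree at most $C$. Let $0<\rho\le1/2$, $\theta\le\rho/4$ and $|I|\ge\rho^{-C}$. If $\|P(x)\|_{\R/\Z}\le\theta$ for at least $\rho|I|$ points of the interval $I$, then some positive integer $q\le\rho^{-C}$ satisfies $\|qP(x)\|_{\R/\Z}\le\rho^{-C}\theta$ for all $x\in I$.
\end{lem}

\subsection{A tree of intervals}

Put $\Lambda=k+s_1+2$ and $\ell_t=2^{\Lambda^t}$, so that $\ell_t\ge\exp\exp t$ for $t\ge1$. Let $\D_t$ be the partition of $\Z$ into the intervals $(m\ell_t,(m+1)\ell_t]$. Its members are the \emph{tree intervals of level $t$}. The \emph{children} of $I\in\D_t$ are the members of $\D_{t-1}$ inside it. For a family $\B$ of tree intervals put $\|\B\|=\sum_{I\in\B}|I|$.

If $\ell_t\le N<\ell_{t+1}$, then Lemma~\ref{pet} applies to $I\in\D_{t+2}$ with $H=\ell_{t-1}$.

\section{Pairwise independent joinings of nilmanifolds}\label{s3}

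In this section we show that the conditional expectations arising from certain joinings are anti-uniform, with constants independent of the dimension.

\begin{lem}\label{corr}
There is $s_2\ge2$ with the following property. Let $K$ be a connected, simply connected nilpotent Lie group of step at most $s_1$, acting on a probability space $(\Omega,m)$ by measure-preserving maps. Let $k_1,\dots,k_{d-1}:\Z\to K$ have logarithms that are polynomials of degree at most $s_1$. Then for all $1$-bounded $\Phi_i$ and $\psi$ and all progressions $P$,
$$\Big|\E_{y\in P}\psi(y)\int\prod_i\Phi_i(k_i(y)z)\,dm(z)\Big|\le C\|\psi\|_{U^{s_2}(P)}.$$
\end{lem}

\begin{proof}
After an affine substitution we have $P=[n]$, and we extend $\psi$ by zero. Each $k_i(y)^{-1}$ has a Taylor expansion $\prod_{l\le s_1^2}a_{i,l}^{\binom yl}$. So these sequences are homomorphic images of one fixed polynomial system in a free nilpotent group, and it suffices to treat that system.

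Write $g\Phi=\Phi\circ g^{-1}$. For a system $\mathbf g=(g_1,\dots,g_r)$ let $L(\psi,\mathbf g)$ be the supremum of
$$\Big|\sum_y\psi(y)\int\Phi_0\prod_ig_i(y)\Phi_i\,dm\Big|$$
over $1$-bounded $\Phi_0,\dots,\Phi_r$. It depends only on the set of sequences and increases with that set. Apply $g_r(y)^{-1}$ to the integrand, remove $\Phi_r$ by the Cauchy--Schwarz inequality, expand the square, and apply $g_r(y)$. This gives
$$L(\psi,\mathbf g)^2\le2\sum_{0\le h<n}L\big(\psi\,\psi(\cdot+h),\mathbf g_h\big),$$
where $\mathbf g_h$ consists of
$$g_r(y)g_r(y+h)^{-1},\qquad g_i(y),\qquad g_r(y)g_r(y+h)^{-1}g_i(y+h)\qquad(i<r).$$
For $h=0$ we may replace $\mathbf g_0$ by $\mathbf g_1$.

The system $\mathbf g_h$ is the $h$-reduction of Walsh. By \cite[Theorem~4.2]{W}, our system has finite complexity $l$. That is, after suitable reorderings it becomes trivial in $l$ reductions, whichever $h$ are used. For the trivial system $L=n\|\psi\|_{U^1}$. Induction and H\"older's inequality give $L(\psi,\mathbf g)\le Cn\|\psi\|_{U^{l+1}}$.
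\end{proof}

\begin{lem}\label{join}
Let $G/\Gamma$ have degree at most $s_1$, dimension at most $D$ and complexity at most $Q\ge2$. Let $H\le G^d$ be closed and connected, and suppose that it projects onto $G\times G$ in every pair of coordinates. Let $\lambda$ be the invariant probability measure on a compact $H$-orbit in $(G/\Gamma)^d$.

Given $Q$-functions $F_1,\dots,F_d$ and $j\in[d]$, there is a $Q^E$-function $\Theta$ such that
$$\Big|\int F_1\otimes\dots\otimes F_d\,d\lambda-\int F_j\Theta\Big|\le\frac1Q
\quad\text{and}\quad
\big|\E_{y\in P}\psi(y)\Theta(g(y))\big|\le C\|\psi\|_{U^{s_2}(P)}$$
for all polynomial sequences $g$, progressions $P$ and $1$-bounded $\psi$. The constant $C$ does not depend on $D$ or $Q$.
\end{lem}

\begin{proof}
The $j$-th marginal of $\lambda$ is Haar measure, and $H$ acts transitively on the $j$-th factor. So $\lambda$ has a disintegration $(\lambda_\xi)$ over this factor with $h_*\lambda_\xi=\lambda_{h_j\xi}$ for all $h\in H$ and all $\xi$. Put
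$$\Theta_0(\xi)=\int\prod_{i\ne j}F_i(z_i)\,d\lambda_\xi(z).$$
Then $\int F_1\otimes\dots\otimes F_d\,d\lambda=\int F_j\Theta_0$.

Let $g$ be a polynomial sequence. Its logarithm has degree at most $s_1$. A linear section of the $j$-th projection of Lie algebras gives $h(y)\in H$ with $h_j(y)=g(y)$ and $\log h$ polynomial of the same degree. For $i\ne j$, a section of the projection to coordinates $(i,j)$ similarly gives $k^{(i)}(y)\in H$ with $i$-th coordinate $h_i(y)$ and trivial $j$-th coordinate. Hence
$$\Theta_0(g(y))=\int\prod_{i\ne j}F_i(h_i(y)z_i)\,d\lambda_\Gamma(z)=\int\prod_{i\ne j}F_i\big((k^{(i)}(y)z)_i\big)\,d\lambda_\Gamma(z).$$
The group $\{h\in H:h_j=e\}$ preserves $\lambda_\Gamma$. So Lemma~\ref{corr} gives the second inequality for $\Theta_0$.

Finally let $\Theta(\xi)=\int_G\Theta_0(\kappa\xi)\rho(\kappa)\,d\kappa$, where $\rho$ is a smooth probability density supported within distance $Q^{-2}$ of the identity. With a standard bump function, $\Theta$ is a $Q^E$-function. The first inequality holds because $F_j$ is $Q$-Lipschitz and the metric is right-invariant. The second survives because each $\kappa g$ is a polynomial sequence.
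\end{proof}

\section{A pointwise generalized von Neumann theorem}\label{s4}

The point of the next result is that $\eta$ and $\delta$ are unrelated. A fixed amount of uniformity on residue classes bounds the average outside a set as small as we wish.

\begin{prop}\label{sparse}
For $0<\delta\le1/2$ there is $M\le M(\delta)$ with the following property. Let $I_0$ be a tree interval and let $\psi=(\psi_1,\dots,\psi_d)$ be $1$-bounded. There are a set $Z\subseteq I_0$ with $|Z|\le\delta|I_0|$ and a family $\B$ with $\|\B\|\le M|I_0|$ such that the following holds.

If $t\ge M$ and $I\in\D_{t+2}$ satisfies $I\subseteq I_0$, $I\notin\B$ and $I\not\subseteq Z$, then there is $q\le\exp\exp M$ with
$$\E_{x\in I}\big(|A_N\psi(x)|-C\eta\big)_+\le\delta+C\,\PP_{y\in I}\big(\|\psi_j\|_{U^{s_2}(I[y,qW])}>\eta\big)$$
for all $\ell_t\le N<\ell_{t+1}$, $j\in[d]$, $W\in\N$ and $\eta>0$.
\end{prop}

\begin{proof}
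Let $\delta_1=(\delta/C)^C$ with $C$ large. Suppose that Theorem~\ref{inv}, for $s_1$ and $\delta_1$, gives dimension at most $D_1$, correlation at least $\theta\le\delta_1$, and complexity and Lipschitz constant at most $1/\theta$. Put
$$Q_0=10dD_1\theta^{-2},\qquad R=\lceil2d(1+D_1)\theta^{-2}\delta^{-1}\rceil,\qquad E=E(dRD_1).$$
Choose an integer $M\le M(\delta)$ with $M\ge4R/\delta_1$ and $\exp\exp(M-1)\ge Q_0^{E^{6R+7}}$.

\step{Step 1. Construction of models.}
A \emph{model} consists of a number $Q$, a polynomial sequence $g$ on a nilmanifold of degree at most $s_1$ and complexity at most $Q$, a modulus $q\le Q$, and $Q$-functions $F_{i,a}$ for $i\in[d]$, $a\in\Z/q\Z$. It defines
$$\tilde\psi_i(y)=F_{i,y\bmod q}(g(y)).$$
Give $I_0$ the model with the one-point nilmanifold, $q=1$, $F_{i,a}=0$ and $Q=Q_0$. We pass down the tree as far as level $M-1$. An interval $I$ is \emph{quiet} if its model satisfies the following conditions.
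\begin{itemize}
\item[(i)] $\|\psi_i-\tilde\psi_i\|_{U^{s_1}(I)}\le\delta_1$ for all $i$.
\item[(ii)] $g$ is not $Q^{E^4}$-obstructed on $I$.
\item[(iii)] $\E_{y\in I}(\psi_i-\tilde\psi_i)(y)\Theta_{y\bmod q}(g(y))\le\delta_1$ for all $i$ and all $Q^E$-functions $\Theta_a$.
\end{itemize}
A quiet interval passes its model to its children. Any other interval makes one \emph{move}, in which $Q$ becomes $Q^{E^6}$.

If (i) fails, we adjoin the nilsequence from Theorem~\ref{inv} and improve $\tilde\psi_i$ by \eqref{energy}. If (iii) fails, we use \eqref{energy} with the functions $\Theta_a$. Both moves lower the energy $\sum_i\sum_{y\in I}(\psi_i-\tilde\psi_i)^2$ by at least $\theta^2|I|$. If (ii) fails, Theorem~\ref{equi}(2) gives each child a model of smaller dimension, and the energy rises by at most $4d|I|/Q_0$. After $R$ moves along a branch we stop, and put the intervals then reached into $Z$. Thus dimensions never exceed $RD_1$, and all intervals considered have length at least $Q^{E^7}$.

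Along a branch there are at most $D_1$ moves of type (ii) for each move of type (i). The initial energy is at most $d|I_0|$. So the intervals that move have total length at most $2d(1+D_1)\theta^{-2}|I_0|\le\delta R|I_0|$, and $|Z|\le\delta|I_0|$.

Let $\B$ consist of those $I\in\D_{t+2}$, $t\ge M$, in which the moving intervals of levels $t-1,\dots,t+2$ cover more than $\delta_1|I|$ points. Then $\|\B\|\le M|I_0|$.

\step{Step 2. Passing to the model.}
Let $I$ and $N$ be as in the statement. Then $I$ is quiet. All but a proportion $\delta_1$ of the intervals $I'\in\D_{t-1}$ inside $I$ are quiet and have the same model as $I$; call these \emph{good}. By (i), Lemma~\ref{pet} and telescoping,
\begin{equation}\label{tomodel}
\E_{x\in I}|A_N\psi(x)-A_N\tilde\psi(x)|\le C\delta_1^c.
\end{equation}

\step{Step 3. Most points are generic.}
Call $x$ \emph{generic} if for no $i\ne i'$ is the sequence $n\mapsto(g(x+p_i(n)),g(x+p_{i'}(n)))$ $Q^{E^2}$-obstructed on $[N]$. We claim that all but $\delta_1|I'|$ points of a good interval $I'$ are generic.

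Suppose not. Then a proportion $\rho\ge\delta_1d^{-2}(3Q^{E^2})^{-2RD_1}$ of the points of $I'$ share the same pair $(i,i')$ and the same characters $(\chi,\chi')\ne(0,0)$. Let $P,P'$ be real polynomials lifting $\chi\circ g,\chi'\circ g$, and put
$$V(x,n)=P(x+p_i(n))+P'(x+p_{i'}(n)),\qquad S(x,n)=V(x,n+1)-V(x,n).$$
At these points $\|S(x,n)\|_{\R/\Z}\le Q^{E^2}/N$ for $n\in[N]$. Apply Lemma~\ref{rec} for each $n\le C$. We obtain $q'\le\rho^{-C}$ with
\begin{equation}\label{small}
\|q'S(x,n)\|_{\R/\Z}\le\rho^{-C}Q^{E^2}/N\qquad(x\in I',\ 1\le n\le C).
\end{equation}

Let $x_0$ be the first point of $I'$, and expand $P(x_0+y)$ and $P'(x_0+y)$ in the basis $\binom ym$. The numbers $S(x_0+u,n)$ with $0\le u\le C$ and $1\le n\le C$ arise from the non-constant coefficients through a fixed integer matrix. This matrix is injective. Indeed, if all these numbers vanish, then $V$ does not depend on $n$. If $m=\max(\deg P,\deg P')\ge1$, differentiating $m-1$ times in $x$ shows that a non-trivial combination of $p_i$ and $p_{i'}$ is constant. This contradicts pairwise independence.

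So by \eqref{small} there is $q''\le Q^{E^3}$ such that the non-constant coefficients of $q''P$ and $q''P'$ are within $Q^{E^4}/N$ of integers. Since $N\ge|I'|^{s_1+2}$, one of $q''\chi,q''\chi'$ shows that $g$ is $Q^{E^4}$-obstructed on $I'$. This contradicts (ii) and proves the claim.

\step{Step 4. The bound at a generic point.}
Let $x$ be generic. Apply Theorem~\ref{equi}(3), with parameter $Q^E$, to $n\mapsto(g(x+p_i(n)))_{i\in[d]}$. Each group $H_P$ projects onto all pairs of coordinates. Let $P$ lie in the class $b$ modulo $q$, and put $a=x+p_j(b)$. By Lemma~\ref{join}, and then by (ii) for $I$ and Theorem~\ref{equi}(1),
\begin{align*}
\E_{n\in P}\prod_i\tilde\psi_i(x+p_i(n))&=\int F_{j,a}\Theta+O(1/Q)\\
&=\E_{y\in I[a,q]}\tilde\psi_j(y)\Theta(g(y))+O(1/Q).
\end{align*}
Replacing $\tilde\psi_j$ by $\psi_j$ costs at most
$$e(a)=\sup_{\Theta'}\big|\E_{y\in I[a,q]}(\psi_j-\tilde\psi_j)(y)\Theta'(g(y))\big|,$$
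where $\Theta'$ runs over the $Q^E$-functions. By (iii), $\E_ae(a)\le2\delta_1$.

Now split $I[a,q]$ into classes modulo $qW$ and use Lemma~\ref{join} on each. Let $\pi(a)$ be the proportion of $y\in I[a,q]$ with $\|\psi_j\|_{U^{s_2}(I[y,qW])}>\eta$. We obtain
$$|A_N\tilde\psi(x)|\le C\eta+\E_{b\in\Z/q\Z}(C\pi+e)(x+p_j(b))+C\delta_1.$$
Average over $x\in I$, and use Step~3 and \eqref{tomodel}. This proves the proposition.
\end{proof}

\section{Reducing the number of lengths}\label{s5}

\subsection{Two lemmas}

The first lemma bounds a number of changes linearly in the dimension. The linearity is essential below.

\begin{lem}\label{chain}
Let $h:\Z^3\to G$ be a polynomial sequence, where $G/\Gamma$ has dimension at most $D$ and complexity at most $Q\ge10$. Put $Q_\infty=Q^{E^{3D+3}}$. Let $B_1\supseteq\dots\supseteq B_m$ be boxes with all sides at least $Q_\infty$, such that every side shrinks by a factor at least $Q_\infty$ at each step.

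Then the following holds for all but at most $2D$ indices $j\ge2$. For each $Q$-function $F$ and each residue class of modulus at most $Q$, the means of $F(h)$ over this class in any two boxes between $B_j$ and $B_{j-1}$ differ by at most $3/Q$.
\end{lem}

\begin{proof}
We use induction on the dimension, keeping $E$ fixed. If $h$ is not $Q^E$-obstructed on $B_j$, it is not so on any larger box, and Theorem~\ref{equi}(1) gives the claim for $j$. This settles dimension zero.

Otherwise let $j_0$ be the first obstructed index, and discard $j_0$ and $j_0+1$. Theorem~\ref{equi}(2), with parameter $Q^E$, approximates $F(h)$ on $B_{j_0+1}$ within $Q^{-E}$. The approximation is given by $Q^{E^2}$-functions of a sequence $h'$ of smaller dimension, one for each class of some modulus $q'\le Q^{E^2}$. Apply the induction hypothesis to $h'$ and the boxes from $B_{j_0+1}$ on, with parameter $Q^{E^3}$, and split the given class modulo $q'$. The total error is $2Q^{-E}+3Q^{-E^3}+O(Q^{E^3}/Q_\infty)\le3/Q$.
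\end{proof}

\begin{lem}\label{coll}
Let $P$ be one of the polynomials $\pm p_i$ or $p_i-p_{i'}$ with $i\ne i'$. Let $S_1,S_2,\dots$ be disjoint subsets of $\Z/W\Z$, each of density at most $\rho$, and let $a_0\in\Z/W\Z$. Then
$$\PP_{a,b\in\Z/W\Z}\big(a\text{ and }a+P(b)+a_0\text{ lie in the same }S_l\big)\le C\rho^c.$$
\end{lem}

\begin{proof}
The probability is at most $\sum_l\sum_\xi|\widehat{1_{S_l}}(\xi)|^2\,|\E_be^{2\pi i\xi P(b)/W}|$. If $\xi/W$ has denominator $r$, the last factor is at most $Cr^{-c}$ by Weyl's inequality. The frequencies with $r>r_0$ thus contribute at most $Cr_0^{-c}$. There are at most $r_0^2$ others, each contributing at most $\rho$. Take $r_0=\rho^{-1/4}$.
\end{proof}

\subsection{Selections}

\begin{de}
A \emph{selection} is a finite family $\SS$ of tree intervals in which each $I\in\D_{t+2}$ carries an integer $N_I\in[\ell_t,\ell_{t+1})$, and the levels of distinct nested members differ by at least $2$. Its \emph{depth} is the largest number of members containing one point. Put
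$$A_\SS\ff(x)=\max\{|A_{N_I}\ff(x)|:x\in I\in\SS\},$$
with value $0$ if there is no such $I$.
\end{de}

\begin{prop}\label{reduce}
Let $J$ be large and $\ep=\ep(J)=1/\log\log\log J$. There is $M\le M(1/J)$ with the following property. For each tree interval $I_0$ and $1$-bounded $\ff$ there are a set $Z\subseteq I_0$ with $|Z|\le|I_0|/J$ and a family $\B$ with $\|\B\|\le M|I_0|$ such that the following holds.

Let $\SS$ be a selection in $I_0$ of depth at most $J$. Suppose that its members have level at least $M+2$, do not belong to $\B$, and are not contained in $Z$. Then some $\SS'\subseteq\SS$ of depth at most $\log J$ satisfies
$$\PP_{x\in I_0}\big(A_\SS\ff(x)>A_{\SS'}\ff(x)+C\ep\big)\le C\ep.$$
\end{prop}

\begin{proof}
Put $\delta=J^{-2}$. Let $\theta=1/M(\ep)$ be the correlation in Theorem~\ref{inv} for $s_2$ and $\ep$, and let $R=\lceil d\theta^{-2}\delta^{-2}\rceil$. Let $M_1$ be given by Proposition~\ref{sparse} for $\delta/R$, and put $Q_1=\exp\exp M_1$. The integer $M\le M(1/J)$ will be taken large in terms of $M_1$ and $R$. We call the tree intervals of level $M$ \emph{leaves}.

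\step{Step 1. Approximation by nilsequences on residue classes.}
Each tree interval $I\subseteq I_0$ of level at least $M$ will carry a modulus $W_I$ and $1$-bounded functions $\phi_I=(\phi_{1,I},\dots,\phi_{d,I})$ on $\Z$. Start with $W_{I_0}=1$ and $\phi_{I_0}=0$. An interval $I$ above the leaves is \emph{calm} if
$$\PP_{y\in I}\big(\|f_i-\phi_{i,I}\|_{U^{s_2}(I[y,qW_I])}>\ep\big)\le\delta\qquad\text{for all }i\in[d],\ q\le Q_1.$$
A calm interval passes its data to its children. Otherwise choose $i,q$ violating this condition, and give the children the modulus $qW_I$. On each class where the norm exceeds $\ep$, improve $\phi_{i,I}$ by Theorem~\ref{inv} and \eqref{energy}, using one new nilsequence. We say that these classes are \emph{updated at $I$}.

Such a step lowers $\sum_i\sum_{y\in I}(f_i-\phi_i)^2$ by at least $\theta^2\delta|I|$. So the non-calm intervals have total length at most $\delta R|I_0|$, and we put them into $\B$. After $R$ such steps along a branch we freeze the data and put the intervals then reached into $Z$. They cover at most $\delta|I_0|$ points. Always $W_I\le Q_1^R$.

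Let $\nu(x)$ be the number of intervals $I\ni x$ at which the class of $x$ is updated. The energy bound gives $\E_{x\in I_0}\nu(x)\le d\theta^{-2}$. Inside a class updated at $I$, it shows that the mean number of updates at or below $I$ is at most $4d\theta^{-2}$. Therefore
\begin{equation}\label{nu}
\E_{x\in I_0}\nu(x)^2\le8d^2\theta^{-4}.
\end{equation}

New data are created on $I_0$ and on the children of non-calm intervals. These intervals have total length at most $(R+1)|I_0|$. On each of them apply Proposition~\ref{sparse}, with $\delta/R$, to the $d$ tuples
$$\big(\phi_1,\dots,\phi_{j-1},(f_j-\phi_j)/2,f_{j+1},\dots,f_d\big),\qquad j\in[d].$$
Add all the resulting exceptional sets and families to $Z$ and $\B$. The required bounds on $Z$ and $\B$ hold, and neither depends on $\SS$.

Each $I\in\SS$ is calm. Write $\tilde A_I=A_{N_I}\phi_I$. Proposition~\ref{sparse} with $W=W_I$ and $\eta=\ep$, together with telescoping, gives
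$$\E_{x\in I}\big(|A_{N_I}\ff(x)-\tilde A_I(x)|-C\ep\big)_+\le C\delta.$$
Since $\SS$ has depth at most $J$, outside a subset of $I_0$ of density $\ep$ we have
\begin{equation}\label{approx}
|A_{N_I}\ff(x)-\tilde A_I(x)|\le C\ep\qquad\text{whenever }x\in I\in\SS.
\end{equation}

\step{Step 2. Jumps.}
For a non-maximal $I\in\SS$ let $I^+$ be the smallest member of $\SS$ strictly containing it. For $b\in\Z/W_I\Z$ put
$$G_I(x,b)=\E_{n\in[N_I],\ n\equiv b\ (W_I)}\prod_i\phi_{i,I}(x+p_i(n)).$$
Define $G_I^+(x,b)$ in the same way with $N_{I^+}$ and $\phi_{I^+}$, keeping the modulus $W_I$. Say that a pair of residues $(a,b)$ \emph{jumps at $I$} if
$$\E_{x\in I[a,W_I]}|G_I(x,b)-G_I^+(x,b)|>\delta.$$
Let $u_I(a)$ be the proportion of $b$ for which $(a,b)$ jumps at $I$, and let $m_I=\E_au_I(a)$. Averaging over $b$ gives
\begin{equation}\label{jump}
|\tilde A_I(x)-\tilde A_{I^+}(x)|\le2u_I(x)+e_I(x)\quad(x\in I),\qquad\E_{x\in I}e_I(x)\le2\delta,
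\end{equation}
for some $e_I\ge0$. Outside a set of density $\ep$, we have $\sum_{I\ni x}e_I(x)\le\ep$.

\step{Step 3. Counting jumps.}
Fix a leaf, and let $W$ be its modulus. The members of $\SS$ containing the leaf form its \emph{chain}, and their moduli divide $W$. On the leaf, $\nu$ depends only on the residue modulo $W$, so we regard it as a function on $\Z/W\Z$.

\emph{Claim.} If $Y\subseteq\Z/W\Z$ and $|Y|\le J$, then at most $M(\ep)\sum_{y\in Y}\nu(y)$ members of the chain have a jumping pair $(a,b)$ with $a+p_i(b)\in Y$ for all $i$.

Discard those $I$ for which a class containing an element of $Y$ is updated between $I^+$ and $I$. There are at most $\sum_Y\nu$ of them. Let $g$ be the product of all the polynomial sequences adjoined to such classes above the leaf, and put
$$h(x,n,n')=\big(g(x+p_i(n)),\,g(x+p_i(n'))\big)_{i\in[d]}.$$
Its dimension is at most $D_Y=M(\ep)\sum_Y\nu$, and $D_Y\le M(1/J)$ because $\nu\le R$.

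Let $I$ be a remaining member and let $(a,b)$ be as in the claim. Then $\phi_I$ and $\phi_{I^+}$ agree on the classes $a+p_i(b)$ modulo $W_I$. Hence
$$\E_{x\in I[a,W_I]}|G_I-G_I^+|^2=\alpha_1-2\alpha_2+\alpha_3,$$
where $\alpha_1,\alpha_2,\alpha_3$ are the means of one function $F(h)$ over the class $(a,b,b)$ modulo $W_I$ in the boxes
$$I\times[N_I]^2,\qquad I\times[N_{I^+}]\times[N_I],\qquad I\times[N_{I^+}]^2.$$
Choose $Q\le\exp\exp M(1/J)$ larger than $Q_1^R$, $6\delta^{-2}$, the complexity, and the Lipschitz constants of all these $F$. Apply Lemma~\ref{chain} to the boxes $I\times[N_I]^2$ along the chain. Its size conditions hold for a suitable $M\le M(1/J)$, because $\log\log Q_\infty\le M(1/J)$. For all but $2D_Y$ further members we get $\alpha_1-2\alpha_2+\alpha_3\le6/Q\le\delta^2$, so there is no jump. The claim follows.

From now on, expectations also include a uniformly random leaf. A leaf is much longer than its modulus, so \eqref{nu} gives $\E\nu^2\le M(\ep)$ for a uniform residue. Let $n(a,b)$ count the members of the chain at which $(a,b)$ jumps. By the claim, there is $V\le M(\ep)$, with $V\ge1$, such that
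\begin{equation}\label{second}
\E\,n(a,b)^2\le V^2.
\end{equation}
We may also assume that if $Y$ consists of $l\le J$ residues, each uniformly distributed, then the expected number of members counted in the claim is at most $Vl$.

\step{Step 4. The new selection.}
Put $L=\lceil V/\ep^2\rceil$ and $\rho=e^{-CL}$ with $C$ large. By the choice of $\ep$, both $d^L$ and $2V/\rho$ are at most $(\log J)^{1/2}$.

Define $\SS''\subseteq\SS$ from the top down. It contains the maximal members of $\SS$. Another member $I$ is put into $\SS''$ when the sum of $m_{I'}$, over the $I'\in\SS$ from just below the last member of $\SS''$ down to and including $I$, exceeds $\rho$. By \eqref{second}, a chain contains on average at most $1+V/\rho$ members of $\SS''$. Keep the first $\lfloor\log J\rfloor$ members on each branch to obtain $\SS'$. The deleted members cover a set of density at most $\ep$.

The members of a chain outside $\SS''$ form \emph{runs} $\mathcal T$ of consecutive intervals. Put $U_{\mathcal T}(a)=\sum_{I\in\mathcal T}u_I(a)$, so that $\E_aU_{\mathcal T}(a)\le\rho$ for the fixed leaf. Let
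$$\EE=\{a\in\Z/W\Z:U_{\mathcal T}(a)>\ep\text{ for some run }\mathcal T\}.$$
By \eqref{approx} and \eqref{jump}, the proposition follows once we show that $\PP(a\in\EE)\le C\ep$.

\step{Step 5. The cube.}
For $a\in\EE$ choose a run $\mathcal T(a)$ as in the definition. Each level set of $\mathcal T(\cdot)$ has density at most $\rho/\ep$. Choose $y_0,b_1,\dots,b_L\in\Z/W\Z$ independently and uniformly, and put
$$Y=\Big\{y_0+\sum_{l=1}^Lp_{w_l}(b_l):w\in[d]^L\Big\}.$$
Let $\Omega$ be the set of pairs $\omega=(l,w)$ with $l\in[L]$ and $w\in[d]^{[L]\setminus\{l\}}$, so that $|\Omega|=Ld^{L-1}$. Define
$$a_\omega=y_0+\sum_{l'\ne l}p_{w_{l'}}(b_{l'}),\qquad b_\omega=b_l.$$
Each pair $(a_\omega,b_\omega)$ is uniformly distributed, and $a_\omega+p_i(b_\omega)\in Y$ for all $i$. Let $\Xi$ count the members of the chain at which some $(a_\omega,b_\omega)$ jumps. Step~3 gives
\begin{equation}\label{upper}
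\E\,\Xi\le Vd^L.
\end{equation}

If $\omega\ne\omega'$, then for some $l$ we have $a_{\omega'}-a_\omega=P(b_l)+a_0$, where $P$ is as in Lemma~\ref{coll} and $a_0$ depends only on the other $b_{l'}$. Also $a_\omega$ is uniform and independent of $(b_1,\dots,b_L)$. So with probability at most $C(\rho/\ep)^c$ do both residues lie in $\EE$ and have the same run.

Call $\omega$ \emph{isolated} if $a_\omega\in\EE$ and this happens for no $\omega'\ne\omega$. Let $n_\omega$ count the jumps of $(a_\omega,b_\omega)$ in the run $\mathcal T(a_\omega)$, with $n_\omega=0$ if $a_\omega\notin\EE$. Isolated elements have disjoint runs, so
$$\Xi\ge\sum_{\omega\text{ isolated}}n_\omega.$$
Averaging over $b_\omega$ shows that $\E\,n_\omega\ge\ep\,\PP(a\in\EE)$. By \eqref{second} and the Cauchy--Schwarz inequality, the non-isolated case contributes at most
$$V\big(C|\Omega|(\rho/\ep)^c\big)^{1/2}\le\ep^2$$
to $\E\,n_\omega$. Comparison with \eqref{upper} gives
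$$Ld^{L-1}\big(\ep\,\PP(a\in\EE)-\ep^2\big)\le Vd^L.$$
Hence $\PP(a\in\EE)\le(d+1)\ep$, as required.
\end{proof}

\section{The convergence theorem}\label{s6}

\begin{thm}\label{thmA}
Let $(X,\X,\mu,T)$ be a m.p.s., let $p_1,\dots,p_d$ be pairwise independent integral polynomials, and let $f_1,\dots,f_d\in L^\infty(\mu)$. Let $A$ be the $L^2$ limit of the averages \eqref{main}. Then for $\mu$-a.e.\ $x$,
$$\sum_{N\ge16:\ |A_N(x)-A(x)|>\tau}\frac1{N\log N\log\log N}<\infty\qquad\text{for all }\tau>0.$$
In particular, for $\mu$-a.e.\ $x$,
$$\lim_{N\to\infty}\frac1{\log\log N}\sum_{n=2}^N\frac{f_1(T^{p_1(n)}x)\cdots f_d(T^{p_d(n)}x)}{n\log n}=A(x).$$
\end{thm}

\begin{proof}
The second assertion follows from the first by Lemma~\ref{thin}.

\step{Step 0. Reductions.}
The case $d=1$ is Bourgain's theorem \cite{B89}, so let $d\ge2$. Split $n$ into residue classes modulo $k!$ and absorb the constant terms into the functions. This preserves pairwise independence and thinness. So we may assume that the polynomials are as in Section~\ref{s2} and that the functions are $1$-bounded. By the ergodic decomposition we may assume that $T$ is ergodic.

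Let $\ZZ$ be the Host--Kra factor of order $s_1-1$ \cite{HK05}. If all $f_i$ are $\ZZ$-measurable, then \eqref{main} converges almost everywhere. Indeed, this holds for continuous functions on nilsystems \cite{L05b}, and it extends by Bourgain's maximal inequality \cite{B89}. By telescoping, it remains to prove the theorem with limit $0$ when $\E(f_j|\ZZ)=0$ for some $j$. The $L^2$ limit of such averages is $0$, for example by Step~3 below.

\step{Step 1. Random lengths.}
For large $K$ choose independent random integers $N_K$ with $2^K\le\log\log N_K<2^{K+1}$, where $\PP(N_K=N)$ is proportional to $1/(N\log N)$. In this range
\begin{equation}\label{law}
\PP(N_K=N)\asymp\frac1{N\log N\log\log N}.
\end{equation}
Define $t_K$ by $\ell_{t_K}\le N_K<\ell_{t_K+1}$. Then
$$t_K\ge c2^K,\qquad t_{K+2}\ge t_K+2,\qquad\PP(t_K=t)\le C2^{-K}\quad\text{for all }t.$$

For the constant $M$ of Proposition~\ref{reduce}, we can choose $K_0(J)\le\log^{C_0}J$, with a constant $C_0\ge1$, such that $t_K\ge M$ for $K\ge K_0(J)$ and $C2^{-K_0(J)}M\le1/J$.

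Fix $\tau>0$. Starting from a large $J_0$, define
$$J_r=\big\lfloor\exp\big(J_{r-1}^{1/(2C_0)}\big)\big\rfloor.$$
Then $\log J_r+K_0(J_r)\le J_{r-1}$. The numbers $J_r$ grow like a tower, so we may fix $J_0$ with $C\sum_{r\ge1}\ep(J_r)\le\tau$.

\step{Step 2. Iteration on the integers.}
Let $H$ be a power of $2$. Let $\mathcal K$ be a finite set of indices of the same parity, large enough that $N_K\ge H^2$. Let $I_0$ be a tree interval whose level exceeds all possible values of $t_K+2$, and let $\ff$ be a $1$-bounded tuple on $\Z$.

Let $\SS$ consist of all $I\in\D_{t_K+2}$ inside $I_0$, for $K\in\mathcal K$, with $N_I=N_K$. It is a selection of depth at most $J_r$ for some $r$, and $A_\SS\ff=\max_{K\in\mathcal K}|A_{N_K}\ff|$ on $I_0$.

Take $Z$ and $\B$ from Proposition~\ref{reduce} for $J_r$. They do not depend on the random lengths. Set aside the members of $\SS$ with $K<K_0(J_r)$. From the others delete those in $\B$ or contained in $Z$. A given tree interval has level $t_K+2$ for some $K\ge K_0(J_r)$ with probability at most $C2^{-K_0(J_r)}$. So the deleted members cover a set of expected density at most $2/J_r$.

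Apply Proposition~\ref{reduce} to what is left, and restore the members set aside. The new selection has depth at most $J_{r-1}$. Repeat with $J_{r-1},\dots,J_1$. We obtain a random selection $\SS_0\subseteq\SS$ of depth at most $J_0$ such that $A_\SS\ff\le A_{\SS_0}\ff+\tau$ outside a set of expected density at most $\tau$.

Let $u(y)=\|f_j\|_{U^{s_1}(I')}$, where $I'$ is the interval $(mH,(m+1)H]$ containing $y$. Apply Lemma~\ref{pet} on each member of $\SS_0$. The $L^2$ bound for the maximal function over tree intervals gives
$$\E_{x\in I_0}A_{\SS_0}\ff(x)\le CJ_0\big((\E_{I_0}u^2)^c+H^{-c}\big).$$
Therefore, with the expectation taken over the random lengths,
\begin{equation}\label{fin}
\E\,\PP_{x\in I_0}\Big(\max_{K\in\mathcal K}|A_{N_K}\ff(x)|>2\tau\Big)\le\tau+\frac{CJ_0}\tau\big((\E_{I_0}u^2)^c+H^{-c}\big).
\end{equation}

\step{Step 3. Transference.}
Apply \eqref{fin} to the functions $y\mapsto f_i(T^yz)$ and integrate over $z\in X$. Put $u_H(z)=\|y\mapsto f_j(T^yz)\|_{U^{s_1}([H])}$. Then
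$$\int u_H^{2^{s_1}}d\mu=H^{-s_1}\sum_{h\in\Z^{s_1}}\Big(1-\frac{|h_1|+\dots+|h_{s_1}|}H\Big)_+\int\prod_{\omega\in\{0,1\}^{s_1}}f_j\circ T^{\omega\cdot h}\,d\mu.$$
The means of the last integral over large boxes tend to a power of the Host--Kra seminorm of $f_j$ \cite{HK05}, which is $0$. Hence $\int u_H^2\,d\mu\to0$ as $H\to\infty$.

Choose $H$ so large that the integral of the right side of \eqref{fin} is at most $2\tau$, and let $\mathcal K$ increase. For each parity and some $K_*$ we obtain
$$(\mu\times\PP)\Big(\sup_{K\ge K_*\text{ of that parity}}|A_{N_K}(z)|>2\tau\Big)\le2\tau.$$
As $\tau$ is arbitrary, for $\mu$-a.e.\ $z$ we have $A_{N_K}(z)\to0$ with probability one. The $N_K$ are independent, so the second Borel--Cantelli lemma gives $\sum_K\PP(|A_{N_K}(z)|>\tau)<\infty$ for all $\tau>0$. By \eqref{law}, this is the assertion.
\end{proof}

\section{Applications}\label{s7}

\subsection{Furstenberg systems}

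Let $\sigma$ be the shift on $[-1,1]^\Z$. A \emph{doubly logarithmic Furstenberg system} of $z\in[-1,1]^\Z$ is given by a weak$^*$ limit point of the measures
$$\frac1{\log\log N}\sum_{n=2}^N\frac{\delta_{\sigma^nz}}{n\log n}.$$

\begin{thm}\label{thmB}
Let $(X,\X,\mu,T)$ be ergodic, let $p$ be an integral polynomial with $\deg p\ge2$, and let $f$ be measurable and $1$-bounded. For a.e.\ $x$ the measures $\E_{n\in[N]}\delta_{\sigma^nz_x}$, where $z_x=(f(T^{p(n)}x))_{n\in\Z}$, converge outside a thin set to a measure $\nu_x$.

Thus $z_x$ has a unique doubly logarithmic Furstenberg system. It is ergodic and isomorphic to the product of an infinite-step pro-nilsystem and a Bernoulli system.
\end{thm}

\begin{proof}
The polynomials $p(n+j)$, $j\in\Z$, have the same leading term, and no two differ by a constant. So they are pairwise independent. By Theorem~\ref{thmA} and Lemma~\ref{thin}, for a.e.\ $x$ the averages along $(\sigma^nz_x)$ of all monomials in finitely many coordinates converge outside one thin set. These monomials span a dense subspace of the continuous functions. This defines $\nu_x$, and Lemma~\ref{thin}(2) gives uniqueness.

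The moments of $\nu_x$ are the $L^2$ limits of the averages. Hence for a.e.\ $x$, $\nu_x$ is the measure obtained along a subsequence in \cite[Section~8]{HSY}, where the stated structure is proved.
\end{proof}

\subsection{Non-commuting transformations}

The averages below converge in $L^2$ by Frantzikinakis and Host \cite{FH}. We follow their deduction and that of \cite[Section~7]{HSY}, with Theorem~\ref{thmB} in place of the conjectural input.

\begin{thm}\label{thmC}
Let $T,S$ be ergodic invertible measure-preserving transformations of $(X,\X,\mu)$, with $T$ of zero entropy. Let $p$ be an integral polynomial with $\deg p\ge2$, and let $f,g\in L^\infty(\mu)$. Then for a.e.\ $x$ the averages
$$\frac1N\sum_{n=1}^Nf(T^nx)\,g(S^{p(n)}x)$$
converge outside a thin set. In particular, their doubly logarithmic version converges almost everywhere.
\end{thm}

\begin{proof}
Let $\ZZ_\infty$ be the infinite-step pro-nilfactor of $S$. If $g$ is $\ZZ_\infty$-measurable, approximate it in $L^2$ by functions $g'$ for which $g'(S^{p(n)}x)$ is a nilsequence for a.e.\ $x$. The Wiener--Wintner theorem for nilsequences \cite[Theorem~2.22]{HK09} and Bourgain's maximal inequality then give convergence almost everywhere along all $N$.

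So assume that $f,g$ are $1$-bounded and $\E(g|\ZZ_\infty)=0$. Let $\nu_x$ be given by Theorem~\ref{thmB} for $S$ and $g$. The factor $\ZZ_\infty$ is characteristic for polynomial averages \cite{L05a}. Hence for a.e.\ $x$ the coordinate $z(0)$ is orthogonal in $L^2(\nu_x)$ to every monomial in $z(-1),z(-2),\dots$. These coordinates generate a $\sigma$-algebra that contains the Pinsker $\sigma$-algebra \cite{RS}. So $z(0)$ is orthogonal to the Pinsker factor.

For a.e.\ $x$ the sequence $(f(T^nx))_n$ is generic for a system of zero entropy. Along lengths outside the thin set, every limit point of the joint empirical measures is a joining of that system with $\nu_x$. In such a joining, a function orthogonal to the Pinsker factor of $\nu_x$ is orthogonal to the zero entropy system (see \cite[Section~7]{HSY}). So the averages tend to $0$ outside the thin set.
\end{proof}

\section{Questions}\label{s8}

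The double logarithm enters twice. The models in Proposition~\ref{sparse} need lengths doubly exponential in their dimension. They must also remain valid from a small power of $N$ up to a large one.

\begin{ques}
Do the logarithmic averages, or the averages \eqref{main} themselves, converge almost everywhere for pairwise independent polynomials?
\end{ques}

Pairwise independence was used only in Step~3 of Proposition~\ref{sparse}. The cube in Proposition~\ref{reduce} needs only that the polynomials be non-constant with non-constant differences.

\begin{ques}
Does Theorem~\ref{thmA} hold for all integral polynomials? Does it hold for commuting transformations?
\end{ques}

\appendix

\section{Two quoted results in the form used above}

\subsection{Proof of Lemma~\ref{pet}}

Let $\delta$ be the left side. We may assume that $H\ge(2/\delta)^C$. Cut $I$ into unions of consecutive intervals $I'$, of length comparable to $N^k$. On a proportion at least $c\delta$ of these pieces, away from the ends of $I$, the mean of $|A_N\ff|$ is at least $\delta/2$. Fix such a piece. Let $f$ be the restriction of $f_j$ to a union of intervals $I'$, of length at most $CN^k$, containing all the points involved.

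By \cite[Theorems~1.1 and~1.6]{KKL} there are $s_1\ge2$ and sets $E_i=\beta_i\cdot[-N^{e_i},N^{e_i}]$, with $1\le|\beta_i|\le C$ and $e_i\ge1$, such that
$$\sum_y\ \E_{h_i^0,h_i^1\in E_i\ (i\le s_1)}\prod_{\omega\in\{0,1\}^{s_1}}f\Big(y+\sum_ih_i^{\omega_i}\Big)\ge c\delta^CN^k.$$
Put $H'=\lfloor c\delta^CH\rfloor$ and $E_i'=\beta_i\cdot[H']$. The multiset $E_i+E_i'$ is within $O(N^{-1/2})$ of $E_i$ in total variation. By the Cauchy--Schwarz inequality, replacing $E_i+E_i'$ by $E_i'$ does not decrease the left side. So the inequality holds, with a smaller $c$, for the sets $E_i'$.

All but a proportion $O(H'/H)$ of the cubes now lie in a single $I'$. Up to this error, the left side is the sum over $I'$ of the same expression for $f1_{I'}$. For a fixed difference $h_i^1-h_i^0$ the remaining average is non-negative, and each difference has probability at most $1/H'$. Summing over all differences, one index at a time, bounds the term of $I'$ by $(H/H')^{s_1}H\|f\|_{U^{s_1}(I')}^{2^{s_1}}$. Adding over the pieces gives $\E_{I'}\|f_j\|_{U^{s_1}(I')}\ge c\delta^C$.

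\subsection{Sources for Theorem~\ref{equi}}

For boxes with long sides, being obstructed is equivalent, up to the value of $E$, to a bound on the smoothness norm of $\chi\circ g$ in \cite{GT}. Part (1) is the quantitative Leibman theorem \cite[Theorems~2.9 and~8.6, with the erratum]{GT}, applied on a residue class.

For (2), the proof of \cite[Proposition~9.2]{GT} gives $g=\varepsilon g'\gamma$. Here $\varepsilon$ is smooth on $B$, $g'$ takes values in a proper rational connected subgroup $G'$, and $\gamma$ is rational with a common denominator, with $\gamma\Gamma$ periodic. Take a congruence subgroup $\Gamma'$ of $G'\cap\Gamma$ contained in every $\gamma(m)\Gamma\gamma(m)^{-1}$. Fix $m_0\in B'$ and put $F_a(h\Gamma')=F(\varepsilon(m_0)h\gamma(a)\Gamma)$.

For (3), the factorization theorem \cite[Theorem~1.19]{GT} gives $g=\varepsilon g'\gamma$ with $g'$ totally equidistributed for a rational subgroup $H$. Split $B$ into progressions on which $\varepsilon$ is nearly a constant $\varepsilon_0$ and $\gamma\Gamma$ is a constant $\gamma_0\Gamma$. The corresponding orbit is $\varepsilon_0H\gamma_0\Gamma$, with group $\varepsilon_0H\varepsilon_0^{-1}$. If a projection of $H$ is a proper subgroup, it is annihilated by a non-trivial horizontal character of controlled size. A multiple of that character annihilates $\gamma$ and is then an obstruction.

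The bounds $Q^E$ with $E=\exp((D+2)^C)$ are those of \cite[Appendix~A]{TT} in one variable. In several variables they follow from the stronger bounds of \cite{Leng}.

\end{document}
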